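\documentclass[11pt, a4paper]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\Kon}{\mathcal{K}_o^n}
\newcommand{\Ken}{\mathcal{K}_e^n}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Ha}{\mathcal{H}^{n-1}}
\newcommand{\sura}{\mathrm{S}}
\newcommand{\dcura}{\widetilde{\mathrm{C}}}
\newcommand{\dd}{\,\mathrm{d}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[Cap concentration of dual curvature measures]{Cap concentration of dual curvature measures and non-existence in the dual Minkowski problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $n\geq 3$ and $q>0$, the mass that a $q$th dual curvature measure puts on a spherical cap is bounded in terms of an upper density bound outside the cap and a global lower density bound. The estimate is optimal up to a constant factor. Consequently, there are smooth positive densities for which the dual Minkowski problem, and in particular the logarithmic Minkowski problem, has no solution with the origin in its interior.
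\end{abstract}
\maketitle

\section{Introduction}

By $\Kon$ we mean the class of compact convex sets in $\R^n$, $n\geq2$, that contain the origin in their interior, and by $\Ken$ the subclass of those with $K=-K$. The Euclidean inner product, norm, unit ball and unit sphere are $\langle\cdot,\cdot\rangle$, $|\cdot|$, $B_n$ and $S^{n-1}$. We use $\mathcal H^k$ for the $k$-dimensional Hausdorff measure, $\vol$ for the volume, and $h_K$ and $\rho_K$ for the support function and the radial function of $K$.

The dual Brunn-Minkowski theory received its counterparts of the surface area measures in the work of Huang, Lutwak, Yang and Zhang \cite{HLYZ}. For $K\in\Kon$, $q\in\R$ and a Borel set $\beta\subseteq S^{n-1}$, the \emph{$q$th dual curvature measure} is
\begin{equation}\label{eq:def}
 \dcura_q(K,\beta)=\frac1n\int_{\alpha_K^*(\beta)}\rho_K(u)^q\dd\Ha(u),
\end{equation}
where $\alpha_K^*(\beta)$ consists of those $u\in S^{n-1}$ for which $K$ has an outer normal in $\beta$ at the point $\rho_K(u)u$. The case $q=n$ is the cone-volume measure. The central question about these measures was raised in the same paper.

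\smallskip
\begin{center}
\begin{minipage}{0.92\textwidth}
\emph{The dual Minkowski problem.} Let $q\in\R$. Which finite Borel measures $\mu$ on $S^{n-1}$ are of the form $\dcura_q(K,\cdot)$ with $K\in\Kon$?
\end{minipage}
\end{center}
\smallskip

\noindent
For $q=n$ this is the \emph{logarithmic Minkowski problem}. When $\mu$ has a density $g$, one is looking for a positive support function $h$ which is a weak solution of
\begin{equation}\label{eq:MA}
 \frac1n\,h\,|\nabla h|^{q-n}\det[h_{ij}+\delta_{ij}h]=g\qquad\text{on }S^{n-1}.
\end{equation}
Here $\nabla h$ is the Euclidean gradient and $[h_{ij}]$ is the spherical Hessian.

For symmetric bodies and $0<q\leq n$ the only obstruction is concentration on subspaces. The case $q=n$ is due to B\"or\"oczky, Lutwak, Yang and Zhang \cite{BLYZ}. For $q<n$ the sharp necessary condition was found by B\"or\"oczky, Henk and Pollehn \cite{BHP}, and its sufficiency was proved in \cite{HLYZ,Zhao18,BLYZZ}.

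\begin{theorem}[\cite{HLYZ,BHP,Zhao18,BLYZZ}]\label{thm:even}
Let $0<q<n$. A non-zero, finite, even Borel measure $\mu$ on $S^{n-1}$ equals $\dcura_q(K,\cdot)$ for some $K\in\Ken$ if and only if
\[
 \frac{\mu(S^{n-1}\cap L)}{\mu(S^{n-1})}<\min\left\{\frac{\dim L}{q},1\right\}
\]
for all linear subspaces $L$ with $0<\dim L<n$.
\end{theorem}

A measure with a density gives no mass to proper subspaces. It is therefore natural to expect that densities bounded away from zero and infinity are admissible also without symmetry. This is known in two cases, by results of Zhao and of Chen and Li.

\begin{theorem}[\cite{Zhao17,CL}]\label{thm:known}
Let $q<0$, or let $n=2$ and $q>0$. Then every Borel function on $S^{n-1}$ that lies between two positive constants is the density of $\dcura_q(K,\cdot)$ for some $K\in\Kon$.
\end{theorem}

For $n\geq3$ and $q>0$ the main difficulty is to keep the origin away from the boundary. There are existence results for discrete measures \cite{Zhu,Monahan} and under group symmetry \cite{Shan,BMZ}. For $q=n$, Chen, Li and Zhu \cite{CLZ} showed that the subspace concentration condition of \cite{BLYZ} is sufficient for all measures, provided that the origin is allowed to lie on the boundary. Bodies with the origin on the boundary and with a positive continuous cone-volume density do occur \cite{CW,BBC}. Solutions are not unique in general, however, so such examples do not exclude another solution in $\Kon$. The necessary conditions of \cite{BH,LW} concern pairs of antipodal atoms and give no information about densities.

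We show that Theorem~\ref{thm:known} fails for all $n\geq3$ and all $q>0$. The reason is a concentration inequality for caps, which requires neither symmetry nor regularity of the body. For the whole paper we fix $e\in S^{n-1}$ and $\eta\in(0,1)$, and we put
\[
 \omega=\{u\in S^{n-1}:\langle u,e\rangle\geq\eta\}.
\]

\begin{theorem}\label{thm:main}
Let $n\geq3$, $q>0$, $K\in\Kon$ and $0<\lambda\leq\Lambda$. Suppose that, as measures,
\begin{equation}\label{eq:hyp}
 \dcura_q(K,\cdot)\geq\lambda\,\Ha\ \text{ on }S^{n-1},\qquad
 \dcura_q(K,\cdot)\leq\Lambda\,\Ha\ \text{ on }S^{n-1}\setminus\omega.
\end{equation}
Then
\begin{equation}\label{eq:main}
 \dcura_q(K,S^{n-1})\leq C\,\Lambda\left(1+\log\frac{\Lambda}{\lambda}\right),
\end{equation}
where $C$ depends only on $n$, $q$ and $\eta$.
\end{theorem}

By Theorem~\ref{thm:known} there is no such inequality in the plane. By Theorem~\ref{thm:even} the cap cannot in general be replaced by two antipodal caps. The dependence on $\lambda$ and $\Lambda$ is best possible, so in particular the lower bound in \eqref{eq:hyp} cannot be dropped.

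\begin{proposition}\label{prop:tight}
Let $n\geq3$ and $q>0$. There are $c>0$ and bodies $K_l\in\Kon$, $l\in\N$, satisfying \eqref{eq:hyp} with constants $\lambda_l\leq\Lambda_l$, such that $\Lambda_l/\lambda_l\to\infty$ and
\[
 \dcura_q(K_l,S^{n-1})\geq c\,\Lambda_l\left(1+\log\frac{\Lambda_l}{\lambda_l}\right).
\]
\end{proposition}

Since $\lambda$ enters \eqref{eq:main} only through a logarithm, the obstruction applies to the high powers of a generic positive function.

\begin{corollary}\label{cor:powers}
Let $n\geq3$ and $q>0$, and let $g$ be a positive continuous function on $S^{n-1}$ whose global maximum points all lie in one open hemisphere. Then for all sufficiently large $t$ there is no $K\in\Kon$ such that $\dcura_q(K,\cdot)$ has density $g^t$.
\end{corollary}

For instance, equation \eqref{eq:MA} with right hand side $\exp(t\langle u,e\rangle)$ has no positive convex solution when $t$ is large. For $q=n$ this shows that the boundary case in \cite{CLZ} is unavoidable even for real analytic data. It also shows that the anisotropic Gauss curvature flow with this weight has no smooth, closed, positively curved, homothetically shrinking solution.

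The method extends to the $L_p$ dual curvature measures of Lutwak, Yang and Zhang \cite{LYZ}, which are given by $\mathrm d\dcura_{p,q}(K,\cdot)=h_K^{-p}\dd\dcura_q(K,\cdot)$. It settles the question of solvability for all smooth positive data in the entire half-plane $p\geq0$.

\begin{theorem}\label{thm:class}
Let $n\geq2$, $p\geq0$ and $q\in\R$. The following are equivalent.
\begin{enumerate}
\item[(i)] Every positive $g\in C^\infty(S^{n-1})$ is the density of $\dcura_{p,q}(K,\cdot)$ for some $K\in\Kon$.
\item[(ii)] Either $p>q$, or $n=2$ and $p=0<q$.
\end{enumerate}
\end{theorem}

That (ii) implies (i) is due to Huang and Zhao \cite{HZ} for $p>q$ and to Chen and Li \cite{CL} in the plane. Our contribution is the converse. For $1<p<q=n$, non-existence with positive continuous data was already known from uniqueness and an example \cite{HugLYZ,CW}. We do not obtain a characterization of all dual curvature measures: \eqref{eq:main} is a necessary condition only, and it does not exclude solutions with the origin on the boundary.

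Section 2 collects notation and bounds the volume of a body by the area of a part of its boundary with normals outside $\omega$. In Section 3 this area is estimated by means of the sublevel sets of the support function. The two estimates are combined in Section 4 to prove Theorem~\ref{thm:main}, Corollary~\ref{cor:powers} and Theorem~\ref{thm:class}. The bodies of Proposition~\ref{prop:tight} are constructed in Section 5.

\section{Preliminaries}

The classical facts used below can be found in Schneider's book \cite{Schneider}. We write $A\lesssim B$ if $A\leq CB$ with a constant $C$ depending only on $n,p,q,\eta$.

For a convex body $K$, let $\partial'K$ be the set of boundary points $x$ with a unique outer unit normal $\nu_K(x)$. Its complement in $\partial K$ is $\Ha$-null. At almost every $u\in S^{n-1}$ the support function is differentiable, and then $\nabla h_K(u)$ is the only boundary point with outer normal $u$. Transferring \eqref{eq:def} to the boundary by the radial map gives (see \cite{HLYZ,LYZ})
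\begin{equation}\label{eq:boundary}
 \dcura_{p,q}(K,\beta)=\frac1n\int_{\nu_K^{-1}(\beta)}\langle x,\nu_K(x)\rangle^{1-p}\,|x|^{q-n}\dd\Ha(x)
\end{equation}
for $K\in\Kon$. Note that $\dcura_{0,q}=\dcura_q$ and
\begin{equation}\label{eq:scaling}
 \dcura_{p,q}(r^{-1}K,\cdot)=r^{p-q}\,\dcura_{p,q}(K,\cdot),\qquad r>0.
\end{equation}

The surface area $\sura(K)=\Ha(\partial K)$ is monotone under inclusion of convex bodies. For the orthogonal projection $K|u^\perp$ along a unit vector $u$ we have $2\,\Ha(K|u^\perp)=\int_{\partial'K}|\langle\nu_K,u\rangle|\dd\Ha$. If $Z\subset\R^d$ is a convex body with centroid at the origin and $Z^\circ$ is its polar body, then
\begin{equation}\label{eq:santalo}
 \mathcal H^d(Z)\,\mathcal H^d(Z^\circ)\leq\mathcal H^d(B_d)^2
 \qquad\text{and}\qquad -Z\subseteq dZ.
\end{equation}
The first statement is the Blaschke-Santal\'o inequality.

We fix the constants
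\[
 a=\frac{\eta}{n2^{n+4}},\qquad v_0=\Bigl(\frac\eta8\Bigr)^n\vol(B_n),\qquad
 b=\begin{cases}\frac{n-1}{n-2},&n\geq3,\\ 2,&n=2,\end{cases}
\]
and for $K\in\Kon$ we define
\[
 \Sigma(K)=\{x\in\partial'K: a\leq|x|\leq1,\ \nu_K(x)\notin\omega\}.
\]
It will be essential that the exponent $b$ in the next lemma exceeds $1$.

\begin{lemma}\label{lem:volume}
Let $K\in\Kon$ contain a unit vector, and suppose that $K\subseteq B_n$ or $\vol(K\cap B_n)\leq v_0$. Then
\[
 \vol(K\cap B_n)\lesssim\Ha(\Sigma(K))^b.
\]
\end{lemma}

\begin{proof}
Put $M=K\cap B_n$, and let $v\in M$ be a unit vector. Let $E$ be the set of all $x\in\partial'M$ with $\nu_M(x)\notin\omega$. From
\[
 0=\int_{\partial'M}\langle\nu_M,e\rangle\dd\Ha\geq\eta\bigl(\sura(M)-\Ha(E)\bigr)-\Ha(E)
\]
we get $\Ha(E)\geq\frac\eta2\sura(M)$. A point of $\partial'M\cap\partial K$ belongs to $\partial'K$, and the two normals agree there. Hence
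\begin{equation}\label{eq:three}
 E\subseteq\Sigma(K)\cup(S^{n-1}\cap\operatorname{int}K)\cup(\partial K\cap aB_n).
\end{equation}
We show that each of the last two sets has measure at most $\frac\eta8\sura(M)$.

The set $S^{n-1}\cap\operatorname{int}K$ is empty if $K\subseteq B_n$. Otherwise $\vol(M)\leq v_0$. The segments joining the origin to this set lie in $M$, so the isoperimetric inequality gives
\[
 \Ha(S^{n-1}\cap\operatorname{int}K)\leq n\,\vol(M)
 \leq\left(\frac{\vol(M)}{\vol(B_n)}\right)^{1/n}\sura(M)\leq\frac\eta8\,\sura(M).
\]

The set $\partial K\cap aB_n$ lies in the boundary of $M_a=K\cap aB_n$. Choose an orthonormal basis $u_1,\dots,u_n$ with $\langle v,u_i\rangle=n^{-1/2}$ for all $i$. The projection $v_i$ of $v$ onto $u_i^\perp$ has length at least $1/2$. All chords of $P_i=M_a|u_i^\perp$ have length at most $2a$, so by Fubini's theorem $\Ha(P_i)\leq4a\,\Ha(P_i+[0,v_i])$. Since $M_a+[0,v]\subseteq2M$, it follows that
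\[
 \Ha(P_i)\leq 2^{n+1}a\,\Ha(M|u_i^\perp)\leq 2^na\,\sura(M).
\]
Every unit vector $\nu$ satisfies $\sum_i|\langle\nu,u_i\rangle|\geq1$, and therefore
\[
 \sura(M_a)\leq2\sum_{i=1}^n\Ha(P_i)\leq n2^{n+1}a\,\sura(M)=\frac\eta8\,\sura(M).
\]

Now \eqref{eq:three} yields $\frac\eta4\sura(M)\leq\Ha(\Sigma(K))$, and it remains to show that $\vol(M)\lesssim\sura(M)^b$. For $n=2$ this holds because $\vol(M)\leq\pi$ and $\sura(M)\geq2$. For $n\geq3$ let $P=M|v^\perp$. Above each point of the relative boundary $\partial P$, the boundary of $M+[0,v]\subseteq2M$ contains a segment of length $1$. Thus $\mathcal H^{n-2}(\partial P)\leq2^{n-1}\sura(M)$. By the isoperimetric inequality in $v^\perp$,
\[
 \vol(M)\leq2\,\Ha(P)\lesssim\mathcal H^{n-2}(\partial P)^{\frac{n-1}{n-2}}\lesssim\sura(M)^b.\qedhere
\]
\end{proof}

\section{Sublevel sets of support functions}

The sphere is covered by the radial projections of the $2n$ facets of the cube $[-1,1]^n$. These pieces are congruent, and we describe only one of them. Let
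\[
 Q=[-1,1]^{n-1},\qquad \pi\colon Q\to S^{n-1},\quad \pi(y)=\frac{(y,1)}{|(y,1)|}.
\]
The Jacobian of $\pi$ lies between $n^{-n/2}$ and $1$. For $K\in\Kon$ the function $f(y)=h_K(y,1)$ is positive and convex on $\R^{n-1}$, and
\begin{equation}\label{eq:compare}
 h_K(\pi(y))\leq f(y)\leq\sqrt n\,h_K(\pi(y)),\qquad y\in Q.
\end{equation}
For $A\subseteq Q$, let $X(A)$ be the set of boundary points of $K$ having an outer normal in $\pi(A)$. For $t>0$ put
\[
 Z_t=\{y\in Q:f(y)\leq t\},\qquad z_t=\Ha(Z_t).
\]
If $z_t>0$, then $Z_t$ is a convex body in $\R^{n-1}$. In this case we denote its centroid by $y_t$ and set $Z_t^\theta=(1-\theta)Z_t+\theta y_t$ for $0<\theta<1$.

Parts (ii) and (iii) of the following lemma are forms of the classical estimate of the subdifferential on a sublevel set. This estimate goes back to Aleksandrov and is basic in the theory of the Monge-Amp\`ere equation (cf.~\cite{Caffarelli}).

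\begin{lemma}\label{lem:sublevel}
Let $K\in\Kon$ and $t>0$.
\begin{enumerate}
\item[(i)] We have $\int_{Z_t}|\nabla h_K(\pi(y))|\dd y\lesssim t$.
\item[(ii)] If $z_t>0$ and $0<\theta<1$, then $\Ha(X(Z_t^\theta))\lesssim(t/\theta)^{n-1}z_t^{-1}$.
\item[(iii)] If $z_t>0$, then $|x|\lesssim t/z_t$ for all $x\in X(Z_t^{1/2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x=(\xi,x_n)\in\partial K$ have the outer normal $\pi(y)$. Then $f(y')\geq\langle\xi,y'\rangle+x_n$ for all $y'$, with equality at $y'=y$. So $\xi$ is a subgradient of $f$ at $y$, and
\begin{equation}\label{eq:xxi}
 |x|\leq|\xi|+|f(y)-\langle\xi,y\rangle|\leq f(y)+n|\xi|.
\end{equation}

(i) A line parallel to the $i$th coordinate axis meets $Z_t$ in an interval on which $f$ is convex with values in $(0,t]$. The integral of $|\partial_if|$ over this interval is at most $2t$. Hence $\int_{Z_t}|\nabla f|\dd y\lesssim t$, and the claim follows from \eqref{eq:xxi}.

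(ii) Let $y\in Z_t^\theta$, and let $\xi$ be a subgradient at $y$. For $y'\in Z_t$ the point $y+\theta(y'-y_t)$ lies in $Z_t$, so
\[
 t\geq f(y+\theta(y'-y_t))\geq\theta\langle\xi,y'-y_t\rangle.
\]
This means that
\begin{equation}\label{eq:polar}
 \xi\in\frac t\theta\,(Z_t-y_t)^\circ.
\end{equation}
The projection $x\mapsto\xi$ is injective on $X(Q)$. Its Jacobian there is the last coordinate of $\nu_K(x)$, which is at least $n^{-1/2}$. Thus (ii) follows from \eqref{eq:polar} and the first part of \eqref{eq:santalo}.

(iii) Since $Z_t\subseteq Q$, the width of $Z_t$ in every direction is $\gtrsim z_t$. By the second part of \eqref{eq:santalo}, $Z_t-y_t$ contains a ball of radius $\gtrsim z_t$ about the origin. Now \eqref{eq:polar} with $\theta=1/2$ gives $|\xi|\lesssim t/z_t$. We conclude by \eqref{eq:xxi} and $z_t\leq2^{n-1}$.
\end{proof}

To treat both theorems at once, we work under one of the following two hypotheses on $K\in\Kon$.
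\begin{enumerate}
\item[(H$_0$)] $n\geq3$, $p=0<q$, and \eqref{eq:hyp} holds with $0<\lambda\leq\Lambda$.
\item[(H$_+$)] $n\geq2$, $0<p<q$, and $\dcura_{p,q}(K,\cdot)\leq\Lambda\Ha$ on $S^{n-1}\setminus\omega$.
\end{enumerate}
With $\log_+=\max\{\log,0\}$, we put for $r>0$
\[
 \Psi(r)=\begin{cases}
 \Lambda\,r^{-q}\bigl(1+\log_+(r^q/\lambda)\bigr)&\text{under (H$_0$)},\\
 \Lambda\,r^{p-q}&\text{under (H$_+$)}.
 \end{cases}
\]
In both cases $\Psi$ is non-increasing.

\begin{lemma}\label{lem:area}
Under {\rm(H$_0$)} or {\rm(H$_+$)} we have $\Ha(\Sigma(K))\lesssim\Psi(1)$.
\end{lemma}

\begin{proof}
It is enough to estimate the measure of $\Sigma(K)\cap X(Q)$. On $\Sigma(K)$ we have $h_K(\nu_K(x))\leq|x|\leq1$. So by \eqref{eq:compare}, $\Sigma(K)\cap X(Q)$ is the union of the sets
\[
 \Sigma_t=\Sigma(K)\cap X(Z_t\setminus Z_{t/2}),\qquad t=2^{-j}\sqrt n,\quad j=0,1,2,\dots
\]
For $x\in\Sigma_t$ we have $t/(2\sqrt n)\leq\langle x,\nu_K(x)\rangle\leq t$ and $a\leq|x|\leq1$. Hence \eqref{eq:boundary} shows that for every Borel set $A\subseteq Z_t$
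\begin{equation}\label{eq:basic}
 \Ha(\Sigma_t\cap X(A))\lesssim t^{p-1}\,\dcura_{p,q}(K,\pi(A)\setminus\omega)
 \leq\Lambda\,t^{p-1}\,\Ha(A).
\end{equation}

First let $A$ consist of those $y\in Z_t$ for which $\nabla h_K(\pi(y))$ either does not exist or has norm at least $a$. Then $\Sigma_t\subseteq X(A)$, and $\Ha(A)\lesssim t$ by Lemma~\ref{lem:sublevel}(i). Therefore
\begin{equation}\label{eq:first}
 \Ha(\Sigma_t)\lesssim\Lambda\,t^p.
\end{equation}
Under (H$_+$) summation over $t$ finishes the proof.

Now assume (H$_0$). Here \eqref{eq:first} is not summable, and we need a second estimate for small $t$. If $z_t=0$, then $\Sigma_t$ is a null set by \eqref{eq:basic}, so let $z_t>0$. For $0<\theta<1$ the set $Z_t\setminus Z_t^\theta$ has measure at most $(n-1)\theta z_t$. We apply \eqref{eq:basic} to this set and Lemma~\ref{lem:sublevel}(ii) to $Z_t^\theta$, and obtain
\[
 \Ha(\Sigma_t)\lesssim\frac{\Lambda\,\theta\,z_t}{t}+\Bigl(\frac t\theta\Bigr)^{n-1}\frac1{z_t}.
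\]
By \eqref{eq:basic} with $A=Z_t$, this holds for $\theta\geq1$ as well. The choice $\theta=t(\Lambda z_t^2)^{-1/n}$ gives
\begin{equation}\label{eq:second}
 \Ha(\Sigma_t)\lesssim\Lambda^{1-\frac1n}\,z_t^{1-\frac2n}.
\end{equation}
On the other hand, the lower bound in \eqref{eq:hyp}, the definition \eqref{eq:def} and Lemma~\ref{lem:sublevel}(iii) imply
\[
 \lambda\,z_t\lesssim\dcura_q\bigl(K,\pi(Z_t^{1/2})\bigr)\lesssim(t/z_t)^q,
\]
that is, $z_t\lesssim(t^q/\lambda)^{1/(q+1)}$. Put $\gamma=\frac{n-2}{n(q+1)}$, which is positive because $n\geq3$. From \eqref{eq:first}, \eqref{eq:second} and $\Lambda^{-1/n}\leq\lambda^{-1/n}$ we get
\[
 \Ha(\Sigma_t)\lesssim\Lambda\,\min\bigl\{1,\ t^{q\gamma}\lambda^{-\gamma-\frac1n}\bigr\}.
\]
The number of values $t=2^{-j}\sqrt n$ for which the minimum equals $1$ is $\lesssim1+\log_+(1/\lambda)$. The remaining minima form a geometric sequence with sum $\lesssim1$. This proves the lemma.
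\end{proof}

\section{Proof of Theorems~\ref{thm:main} and \ref{thm:class}}

We have no bound on the diameter or on the eccentricity of $K$. For this reason we apply Lemmas~\ref{lem:volume} and \ref{lem:area} at every scale, which leads to a tail estimate for the radial function.

\begin{lemma}\label{lem:tail}
Under {\rm(H$_0$)} or {\rm(H$_+$)} we have for all $r>0$
\[
 \Ha(\{u\in S^{n-1}:\rho_K(u)\geq r\})\lesssim\min\{1,\Psi(r)^b\}.
\]
\end{lemma}

\begin{proof}
Let $R=\max_{x\in K}|x|$ and $v(r)=\vol(r^{-1}K\cap B_n)$. The left hand side vanishes for $r>R$, and it is at most $n\,v(r)\leq n\,\vol(B_n)$. So it suffices to show that
\begin{equation}\label{eq:v}
 v(r)\lesssim\Psi(r)^b,\qquad 0<r\leq R.
\end{equation}
The body $r^{-1}K$ contains a unit vector. By \eqref{eq:scaling} it satisfies the same hypothesis as $K$, with the density bounds multiplied by $r^{p-q}$. Hence Lemma~\ref{lem:area} gives $\Ha(\Sigma(r^{-1}K))\lesssim\Psi(r)$. By Lemma~\ref{lem:volume}, \eqref{eq:v} holds whenever $r=R$ or $v(r)\leq v_0$.

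In the remaining case let $r'$ be the smallest number in $[r,R]$ with $r'=R$ or $v(r')\leq v_0$. Since $v$ is continuous and $v(r)>v_0$, we have $v(r')\geq v_0$. Consequently,
\[
 v(r)\leq\vol(B_n)\lesssim v(r')\lesssim\Psi(r')^b\leq\Psi(r)^b.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\ell=1+\log(\Lambda/\lambda)\geq1$. If $r^q=\Lambda\ell s$ with $s\geq1$, then
\[
 \Psi(r)=\frac{\ell+\log\ell+\log s}{\ell s}\leq\frac{2+\log s}{s}.
\]
By \eqref{eq:def} and Lemma~\ref{lem:tail},
\begin{align*}
 \dcura_q(K,S^{n-1})&=\frac{\Lambda\ell}{n}\int_0^\infty\Ha(\{\rho_K^q\geq\Lambda\ell s\})\dd s\\
 &\lesssim\Lambda\ell\left(1+\int_1^\infty\Bigl(\frac{2+\log s}{s}\Bigr)^b\dd s\right).
\end{align*}
The last integral is finite since $b>1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:powers}]
The set of maximum points of $g$ is compact, so we may choose $e$ and $\eta$ such that it lies in the interior of $\omega$. Let $g_0=\min g$, let $g_1$ be the supremum of $g$ outside $\omega$, and fix $g_2$ with $g_1<g_2<\max g$. Suppose that $g^t$, $t>0$, is the density of $\dcura_q(K,\cdot)$ for some $K\in\Kon$. Theorem~\ref{thm:main} with $\lambda=g_0^t$ and $\Lambda=g_1^t$ gives
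\[
 g_2^t\,\Ha(\{g>g_2\})\leq C\,g_1^t\bigl(1+t\log(g_1/g_0)\bigr),
\]
which is false for large $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
Huang and Zhao \cite{HZ} proved that for $p>q$ every positive H\"older continuous function on $S^{n-1}$ is the density of $\dcura_{p,q}(K,\cdot)$ for some $K\in\Kon$. Together with Theorem~\ref{thm:known} this shows that (ii) implies (i).

If (ii) fails, there are three cases. If $p=q$, then \eqref{eq:boundary} and $\langle x,\nu_K(x)\rangle\leq|x|$ give
\[
 \dcura_{p,p}(K,S^{n-1})\geq\dcura_0(K,S^{n-1})=\vol(B_n)
\]
for all $K\in\Kon$, so small constant densities do not occur. If $p=0<q$ and $n\geq3$, then Corollary~\ref{cor:powers} applies.

It remains to treat $0<p<q$. Let $U$ be a closed cap of positive measure in the interior of $\omega$. For $0<\Lambda<1$ choose a smooth positive $g$ with $g=1$ on $U$ and $g=\Lambda$ outside $\omega$. Suppose that $g$ is the density of $\dcura_{p,q}(K,\cdot)$ with $K\in\Kon$, so that (H$_+$) holds. We show that $\Lambda\gtrsim1$, which completes the proof.

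Let $d=q-p$ and $\varepsilon=d(b-1)/2$, so that $0<d-\varepsilon<d+\varepsilon<db$. For $k=d\pm\varepsilon$, Lemma~\ref{lem:tail} gives
\begin{equation}\label{eq:moment}
 \dcura_k(K,S^{n-1})\lesssim\int_0^\infty r^{k-1}\min\{1,(\Lambda r^{-d})^b\}\dd r
 \lesssim\Lambda^{k/d}\leq\Lambda^{1-\varepsilon/d}.
\end{equation}
Write $h=h_K$ and $w=|\nabla h|/h$. Then $w\geq1$ almost everywhere. In \eqref{eq:boundary}, the integrand of $\dcura_k$ is that of $\dcura_{p,q}$ multiplied by $\langle x,\nu_K(x)\rangle^p|x|^{k-q}$. Since $k-q=-p\pm\varepsilon$, we obtain
\begin{equation}\label{eq:lower}
 \dcura_k(K,S^{n-1})\geq\int_Uh^p|\nabla h|^{k-q}\dd\Ha\geq\int_Uw^{-p-\varepsilon}h^{\pm\varepsilon}\dd\Ha.
\end{equation}
Put $\alpha=\varepsilon/(p+\varepsilon)$ and $F=w\min\{h,1/h\}^\alpha$. Using \eqref{eq:moment} and \eqref{eq:lower} with both signs, we find
\begin{equation}\label{eq:F}
 \int_UF^{-p-\varepsilon}\dd\Ha\lesssim\Lambda^{1-\varepsilon/d}.
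\end{equation}
By Lemma~\ref{lem:sublevel}(i) and \eqref{eq:compare} we have $\int_{\{h\leq t\}}|\nabla h|\dd\Ha\lesssim t$ for all $t>0$. So the integral of $w$ over each set $\{2^{j-1}<h\leq2^j\}$, $j\in\mathbb Z$, is $\lesssim1$, and
\[
 \int_UF\dd\Ha\lesssim\sum_{j\in\mathbb Z}2^{-\alpha|j|}\lesssim1.
\]
By Jensen's inequality the left hand side of \eqref{eq:F} is $\gtrsim1$, where $U$ is regarded as fixed in terms of $\eta$. Hence $\Lambda\gtrsim1$.
\end{proof}

\begin{remark}
For the classical $L_p$ Minkowski problem, that is, for $q=n$, the argument also covers $-1<p<0$ when $n\geq3$. Suppose that $\dcura_{p,n}(K,\cdot)$ satisfies the two bounds in \eqref{eq:hyp}, and let the implied constants depend also on $\Lambda/\lambda$. We claim that $\dcura_{p,n}(K,S^{n-1})\lesssim\Lambda$.

By \eqref{eq:scaling} we may assume that $\max_{x\in K}|x|=1$. Then $\dcura_{p,n}(K,S^{n-1})\leq\vol(K)\lesssim1$, and so $\Lambda\lesssim1$. By \eqref{eq:boundary} and Lemma~\ref{lem:sublevel}(ii) with $\theta=1/2$ we have $\lambda z_t^2\lesssim t^{n-p}$. The proofs of \eqref{eq:basic} and \eqref{eq:first} did not use the sign of $p$. Summing over dyadic $t$ and splitting the sum at $t=\Lambda^{1/(n-2-p)}$, we get
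\[
 \Ha(\Sigma(K))\lesssim\sum_t\min\bigl\{\Lambda t^p,\ \Lambda^{\frac12}\,t^{\frac{n-2+p}{2}}\bigr\}
 \lesssim\Lambda^{\frac{n-2}{n-2-p}}.
\]
Lemma~\ref{lem:volume} and $p>-1$ now give $\vol(K)\lesssim\Lambda^{(n-1)/(n-2-p)}\lesssim\Lambda$, which proves the claim.

Thus for $n\geq3$ and $-1<p<1$ there are smooth positive data for which the $L_p$ Minkowski problem has no solution in $\Kon$. In $\R^3$ the endpoint $-1$ is sharp, since Chou and Wang \cite{CW} obtained solutions in $\Kon$ for all such data when $-n<p\leq2-n$.
\end{remark}

\section{Proof of Proposition~\ref{prop:tight}}

The examples are rounded cones of revolution with apex near the origin. Their lateral area is spread over about $l$ dyadic levels of the support function. We may assume that $e$ is the last coordinate vector. For $l\geq1$ put
\[
 m=1+\frac2q,\qquad\sigma=\exp(-l),\qquad\delta=\sigma^m,
\]
and define
\[
 \varphi(s)=\left(\frac{\log(1+s/\sigma)}{l}\right)^m,\qquad 0\leq s\leq\tfrac12.
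\]
The function $\varphi$ is increasing and of class $C^1$, with $\varphi(0)=0$ and $4^{-m}\leq\varphi(\frac12)\leq1$. Consider the convex arc
\[
 (\gamma_1(s),\gamma_2(s))=\int_0^s\varphi'(\tau)\bigl(\cos(\tfrac\pi4+\tau),\sin(\tfrac\pi4+\tau)\bigr)\dd\tau,
 \qquad0\leq s\leq\tfrac12.
\]
Both of its coordinates lie between $\varphi(s)/4$ and $\varphi(s)$. Let $M_l$ be the convex hull of the points $(\gamma_1(s)v,\gamma_2(s))$ with $v\in S^{n-2}$ and $0\leq s\leq\frac12$, and set
\[
 K_l=M_l+\delta B_n\in\Kon.
\]
The body $K_l\subseteq2B_n$ contains a circular cone with apex at the origin whose height and base radius lie between $4^{-m-1}$ and $1$. Hence
\begin{equation}\label{eq:mass}
 \dcura_q(K_l,S^{n-1})\gtrsim1.
\end{equation}

Write $u\in S^{n-1}\setminus\{\pm e\}$ as $u=(v\sin\theta,-\cos\theta)$ with $v\in S^{n-2}$ and $0<\theta<\pi$. Let $s$ be the point of $[0,\frac12]$ nearest to $\theta-\frac\pi4$. The only boundary point of $K_l$ with outer normal $u$ is
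\[
 x=(\gamma_1(s)v,\gamma_2(s))+\delta u.
\]
The map $u\mapsto x$ is injective and locally Lipschitz, and near $-e$ it equals $\delta u$. By \eqref{eq:boundary} and the area formula, $\dcura_q(K_l,\cdot)$ has on $S^{n-1}\setminus\{e\}$ the density
\begin{equation}\label{eq:density}
 g=\frac1n\,h\,|x|^{q-n}\,(\delta+\psi)\left(\delta+\frac{\gamma_1(s)}{\sin\theta}\right)^{n-2}.
\end{equation}
Here $h=h_{K_l}(u)$, and $\psi=\varphi'(s)$ if $\frac\pi4<\theta<\frac\pi4+\frac12$, while $\psi=0$ otherwise. Since $\delta\leq h\leq|x|\leq2$, the first bound in \eqref{eq:hyp} holds with
\[
 \lambda_l=\frac{\delta^{n+q}}{n2^n}.
\]

Next we show that $g\lesssim1/l$ outside $\omega$. If $\theta\leq\frac\pi4$, then $g=\delta^q/n\leq\sigma\leq1/l$. So let $\theta>\frac\pi4$ and $u\notin\omega$, in which case $\sin\theta\gtrsim1$. Put $r=\delta+\varphi(s)\in[\delta,2]$. We have $\max\{\delta,\varphi(s)/4\}\leq|x|\leq r$, so $|x|$ is comparable to $r$. Thus \eqref{eq:density} gives
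\begin{equation}\label{eq:upper}
 g\lesssim\delta\,r^{q-1}+h\,r^{q-2}\psi.
\end{equation}
The first term is $\lesssim\delta^{\min\{1,q\}}\leq\sigma\leq1/l$. The second term is non-zero only for $\theta=\frac\pi4+s$, and then
\[
 h=\delta+\int_0^s\varphi'(\tau)\sin(s-\tau)\dd\tau\leq\delta+sr,\qquad
 \psi\leq\frac{m\,r^{1-1/m}}{l\,(s+\sigma)}.
\]
With $k=q-1/m>0$ it follows that
\[
 h\,r^{q-2}\psi\lesssim\frac1l\left(\frac{\delta\,r^{k-1}}{\sigma}+r^k\right)
 \lesssim\frac1l\left(\frac{\delta^{\min\{1,k\}}}{\sigma}+1\right)\lesssim\frac1l,
\]
because $\delta\leq\sigma$ and $\delta^k=\sigma^{q+1}\leq\sigma$.

So by \eqref{eq:upper} the second bound in \eqref{eq:hyp} holds with $\Lambda_l=C/l$, where $C\geq1$ depends only on $n$, $q$ and $\eta$. Then $\Lambda_l/\lambda_l\to\infty$ and $1+\log(\Lambda_l/\lambda_l)\lesssim l$. Together with \eqref{eq:mass} this yields
\[
 \Lambda_l\left(1+\log\frac{\Lambda_l}{\lambda_l}\right)\lesssim1\lesssim\dcura_q(K_l,S^{n-1}),
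\]
and Proposition~\ref{prop:tight} is proved.\qed

\end{document}
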